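\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{fact}[lem]{Fact}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Real}{Re}

\begin{document}
\title[A volume bound and uniqueness of fillings]
{A volume bound from Sasakian geometry \\ and uniqueness for K\"ahler-Einstein fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Bishop-Gromov inequality with complex projective space as the model,
assuming only a positive lower bound on the Ricci curvature, for every geodesic ball
of a K\"ahler manifold on which the K\"ahler form is exact.
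We also prove a Bando-Mabuchi theorem with boundary for Sasaki-Einstein cones.
In particular, every smooth solution of the K\"ahler-Einstein Dirichlet problem with
positive curvature on the unit ball of $\mathbb{C}^{N}$ is radial.
\end{abstract}
\maketitle

\section{Introduction}
Two K\"ahler geometries are attached to a Sasaki manifold $(S,g)$: the {\bf cone}
$(C(S),dr^{2}+r^{2}g)$, and the {\bf transverse structure} of the Reeb foliation.
Nitta and Sekiya \cite{NS} bounded the diameter of $S$ when the transverse Ricci
curvature is positive. They used the bound to extend the uniqueness theorem of Bando
and Mabuchi \cite{BM} to Sasaki-Einstein metrics.

This paper proves a comparison theorem and a uniqueness theorem in the open
counterpart of that setting, where the K\"ahler form is exact.
Give $\CP^{n}$ holomorphic sectional curvature $4$. Then $Ric=(2n+2)g$, and a ball of
radius $r\leq\pi/2$ has volume
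\begin{equation*}
V_{0}(r)=\frac{\pi^{n}}{n!}\sin^{2n}r.
\end{equation*}

\begin{mainthm}\label{A}
Let $(M,g,\omega)$ be a K\"ahler manifold of complex dimension $n$ with
$Ric\geq(2n+2)g$. Let $p\in M$ and $R>0$ be such that the closed balls
$\bar B(p,r)$, $r<R$, are compact, and put $V(r)=\Vol B(p,r)$.
\begin{enumerate}
\item If $\omega$ is exact on $B(p,R)$, then $R\leq\pi/2$ and $V(r)/V_{0}(r)$ is
non-increasing on $(0,R]$.
\item Suppose that $\omega$ vanishes on $\pi_{2}(B(p,R))$, or that no geodesic from
$p$ has a conjugate point at length less than $R$. Then $R\leq\pi/2$ and
$V(r)\leq V_{0}(r)$ for $r\leq R$. Equality holds for some $r$ if and only if
$B(p,r)$ is holomorphically isometric to the ball of radius $r$ in $\CP^{n}$.
\end{enumerate}
\end{mainthm}

Comparison with $\CP^{n}$ was known under a bound on the bisectional curvature
(Li and Wang \cite{LW}), or under separate bounds on the holomorphic sectional and
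orthogonal Ricci curvatures (Ni and Zheng \cite{NZ}).
Under a Ricci bound alone the Laplacian comparison fails, and so does the diameter
comparison; see \cite{L2}. The closest result is due to G. Liu \cite{L1}, who
obtained the volume comparison for real analytic metrics and sufficiently small radii
by a power series expansion. The total volume was bounded by Fujita \cite{Fu} and
K. Zhang \cite{Z}; see \cite{DS,LMZ} for recent developments.

Theorem \ref{A} implies Cheng's eigenvalue comparison with $\CP^{n}$ (Corollary
\ref{cheng}). It also gives a sharp Myers type theorem for Sasaki manifolds with no
topological hypothesis (Corollary \ref{nodal}).
Part (1) is false without exactness. The inequality $V\leq V_{0}$ may hold for all
balls, but we do not prove this; see Section 5.

Our second theorem concerns the Dirichlet problem for K\"ahler-Einstein metrics of
positive curvature.

\begin{mainthm}\label{B}
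Let $(S,g)$ be a compact Sasaki-Einstein manifold of dimension $2n+1\geq3$. Put
$N=n+1$, $\Omega=\{0<r\leq1\}\subset C(S)$ and $\omega_{0}=\ddb r^{2}$.
Let $u\in C^{\infty}(\Omega)$ be bounded, with
$C^{-1}\omega_{0}\leq\ddb u\leq C\omega_{0}$ for some $C>0$. If
\begin{equation}\label{KE}
(\ddb u)^{N}=\lambda e^{-(N+1)u}\omega_{0}^{N},\qquad u|_{r=1}=0
\end{equation}
for a constant $\lambda>0$, then
\begin{equation*}
u=\log(1-a+ar^{2})
\end{equation*}
for a root $a\in(0,1)$ of $a^{N}(1-a)=\lambda$.
\end{mainthm}

Thus there are two solutions, one, or none, according as $\lambda$ is less than, equal
to, or greater than $N^{N}/(N+1)^{N+1}$.
When $S$ is the round sphere, the conditions at the vertex hold for every
plurisubharmonic solution which is smooth on the closed unit ball.

Equation \eqref{KE} on domains of $\mathbb{C}^{N}$ was studied by Berman and
Berndtsson \cite{BB1,BB2} and by Guedj, Kolev and Yeganefar \cite{GKY}. It was studied
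near log terminal singularities by Guedj and Trusiani \cite{GT}.
The uniqueness results in \cite{BB1,BB2,GKY} concern $S^{1}$-invariant solutions, and
the question without that assumption was left open there. To our knowledge it has not
been answered since. For $N=1$ the symmetry follows from the moving plane method
\cite{GNN}. For $N\geq2$ that method is unavailable, because real reflections do not
preserve the complex Monge-Amp\`ere operator.

Section 2 collects the Sasakian geometry that we need.
In Section 3 we prove Theorem \ref{A} by regarding a ball of $M$ as the shadow of a
ball in a Sasaki manifold. In Section 4 we prove Theorem \ref{B} by combining a
subharmonic function with a Pohozaev identity. Section 5 discusses the hypotheses.

\section{Brief review of Sasakian geometry}
\subsection{Sasaki manifolds}
We refer to \cite{BG} for this subsection and the next. All manifolds are connected.
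Let $(S,g)$ be a Sasaki manifold of dimension $2n+1$, with Reeb field
$\xi=J(r\partial_{r})$ and contact form $\eta=g(\xi,\cdot)$.
The field $\xi$ is a unit Killing field, and the transverse K\"ahler form is
$\frac12d\eta$. For $X,Y\in\ker\eta$ we have
\begin{gather}
Ric(X,Y)=Ric^{T}(X,Y)-2g(X,Y),\qquad Ric(\cdot,\xi)=2n\eta,\label{ric}\\
R^{T}(X,Y,Y,X)=R(X,Y,Y,X)+3g(X,JY)^{2}.\label{oneill}
\end{gather}
The metric $g$ is Einstein if and only if the cone is Ricci-flat.

\subsection{The lift of an exact K\"ahler manifold}
Let $(U,g,\omega)$ be a K\"ahler manifold with $\omega=d\alpha$. On
$\hat U=U\times\mathbb{R}$, with coordinate $\theta$ on $\mathbb{R}$, put
\begin{equation*}
\eta=d\theta+2\alpha,\qquad \hat g=g+\eta\otimes\eta.
\end{equation*}
This is a Sasaki metric with Reeb field $\xi=\partial_{\theta}$ and transverse metric
$g$. The projection ${\rm pr}:\hat U\to U$ is a Riemannian submersion, and the
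translations in $\theta$ are isometries. By \eqref{ric},
\begin{equation}\label{lift}
Ric_{g}\geq(2n+2)g\quad\Longrightarrow\quad Ric_{\hat g}\geq2n\hat g.
\end{equation}
Since $\xi$ is Killing, $\eta(\dot\gamma)$ is constant along every geodesic $\gamma$
of $\hat U$. The geodesics with $\eta(\dot\gamma)=0$ are the horizontal lifts of the
geodesics of $U$.

\subsection{A frame on the cone}\label{frame}
On $C(S)$ put $t=\log r^{2}$. The vector field
\begin{equation*}
Z_{0}=\tfrac12(r\partial_{r}-\sqrt{-1}\,\xi)=\partial_{t}-\tfrac{\sqrt{-1}}{2}\xi
\end{equation*}
is holomorphic, and $Z_{0}t=1$. Choose holomorphic coordinates
$(\zeta,z^{1},\dots,z^{n})$ with $Z_{0}=\partial_{\zeta}$. Then
$t=\zeta+\bar\zeta+k(z)$ for a real function $k$. The fields
$Z_{\alpha}=\partial_{\alpha}-k_{\alpha}\partial_{\zeta}$ annihilate $t$ and commute
with $Z_{0}$ and $\bar Z_{0}$, so they can be regarded as fields on $S$.

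For a function $f$ write $f_{A}=Z_{A}f$ and
$f_{A\bar B}=\partial\bar\partial f(Z_{A},\bar Z_{B})$. Then
\begin{equation}\label{hess}
f_{0\bar0}=Z_{0}\bar Z_{0}f,\qquad f_{\alpha\bar0}=Z_{\alpha}\bar Z_{0}f,\qquad
f_{\alpha\bar\beta}=Z_{\alpha}\bar Z_{\beta}f+k_{\alpha\bar\beta}\bar Z_{0}f.
\end{equation}
At the point where we compute, we always arrange
$k_{\alpha\bar\beta}=\delta_{\alpha\beta}$. There $\omega_{0}$ has matrix $e^{t}I$.
We put $|\partial_{b}f|^{2}=\sum_{\alpha}|f_{\alpha}|^{2}$.

By \eqref{hess}, $\sum_{\alpha}f_{\alpha\bar\alpha}=n\,\partial_{t}f+Lf$, where $L$ is
an operator on $S$. Comparing with the Laplacian of the cone gives
$4L=\Delta_{S}-\xi^{2}$, where $\Delta_{S}=\dv\nabla$. In the same way,
$4|\partial_{b}f|^{2}=|\nabla f|^{2}-(\xi f)^{2}$ for real functions on $S$.
Let $S$ be compact, with normalized volume measure $d\sigma$. Then for every real
function $w$ on $S$ and every smooth function $F$ of one variable,
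\begin{equation}\label{parts}
\int_{S}F(w)\,Lw\,d\sigma=-\int_{S}F'(w)|\partial_{b}w|^{2}\,d\sigma.
\end{equation}

\section{A volume bound for exact K\"ahler balls}
Until the end of the proof of Theorem \ref{A}(1), we assume that $\omega=d\alpha$ on
$U=B(p,R)$. We work in the lift $\hat U$ with base point $o=(p,0)$.

\subsection{Highest geodesics}
Let $K_{r}$ be the closed ball of radius $r<R$ about $o$. A unit speed curve from $o$
of length at most $r$ projects into the compact set $\bar B(p,r)$, and it satisfies
$|\dot\theta|\leq1+2\sup_{\bar B(p,r)}|\alpha|$. Hence $K_{r}$ is compact, and each of
its points is joined to $o$ by a minimizing geodesic.

For a unit vector $v\in T_{o}\hat U$ put
\begin{equation*}
\gamma_{v}(s)=\exp_{o}(sv),\qquad q(v)=\eta(v),\qquad
F_{s}(v)={\rm pr}(\gamma_{v}(s)).
\end{equation*}
Let $\Sigma_{+}$ be the hemisphere $\{q\geq0\}$, and let $\mathcal{J}(s,v)$ be the
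Jacobian of the map $v\mapsto\gamma_{v}(s)$ on the unit sphere.
By \eqref{lift}, the classical comparison theorem applies in the following form.

\begin{fact}[Bishop; see \cite{P}]\label{bishop}
Suppose that $\gamma_{v}$ is minimizing on $[0,r]$ and $r<\pi$. Then
$\mathcal{J}(s,v)/\sin^{2n}s$ is non-increasing on $(0,r]$ and tends to $1$ as
$s\to0$. If it equals $1$ at $s=r$, then every plane containing $\dot\gamma_{v}(s)$,
$s\leq r$, has sectional curvature $1$.
\end{fact}

Call a point of $K_{r}$ {\it highest} if it maximizes $\theta$ among the points of
$K_{r}$ in its fiber. Define
\begin{equation*}
A_{r}=\{v\in\Sigma_{+}\ |\ \gamma_{v}\text{ is minimizing on }[0,r]
\text{ and }\gamma_{v}(r)\text{ is highest in }K_{r}\}.
\end{equation*}
The maximum of $\theta$ on the fibers of $K_{r}$ is upper semicontinuous, so $A_{r}$
is a Borel set.

\begin{lem}\label{cover}
Let $0<s<r<R$.
\begin{enumerate}
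\item $B(p,r)\subset F_{r}(A_{r})$.
\item $F_{s}$ maps $A_{r}$ injectively into $\bar B(p,s)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $y\in B(p,r)$. The horizontal lift of a shortest curve from $p$ to $y$ shows
that the fiber over $y$ meets $K_{r}$. By compactness the fiber contains a highest
point $x$. Its distance from $o$ is exactly $r$, since otherwise the points just above
$x$ would lie in $K_{r}$.

Write $x=\gamma_{v}(r)$ with $\gamma_{v}$ minimizing. If the endpoint is moved along
$\xi$, the first variation of length is $\hat g(\xi,\dot\gamma_{v}(r))=q(v)$. If
$q(v)<0$, the points just above $x$ would again lie in $K_{r}$. So $v\in A_{r}$ and
$y=F_{r}(v)$.

(2) Let $v\in A_{r}$. We claim that $\gamma_{v}(s)$ is highest in $K_{s}$. Suppose
that its translate by some $\delta>0$ lies in $K_{s}$. Following the translate of
$\gamma_{v}|_{[s,r]}$, we see that the translate of $\gamma_{v}(r)$ lies in $K_{r}$.
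This contradicts $v\in A_{r}$.

Consequently, if $v,v'\in A_{r}$ and $F_{s}(v)=F_{s}(v')$, then
$\gamma_{v}(s)=\gamma_{v'}(s)$. Both geodesics remain minimizing beyond time $s$, so
$v=v'$. Finally, $F_{s}(v)\in\bar B(p,s)$ because ${\rm pr}$ does not increase
lengths.
\end{proof}

The next lemma is the infinitesimal form of Cauchy's formula for the area of a shadow.

\begin{lem}\label{jacobian}
The Jacobian of $F_{s}$ at $v\in\Sigma_{+}$ is $q(v)\mathcal{J}(s,v)$. Moreover,
$\int_{\Sigma_{+}}q\,dv=\pi^{n}/n!$.
\end{lem}
\begin{proof}
By the Gauss lemma, the differential of $v\mapsto\gamma_{v}(s)$ takes values in the
hyperplane $\dot\gamma_{v}(s)^{\perp}$. The map $d\,{\rm pr}$ is the orthogonal
projection onto $\xi^{\perp}$ followed by an isometry. It therefore multiplies volumes
in that hyperplane by $|\hat g(\xi,\dot\gamma_{v}(s))|=q(v)$.

In the same way, $q$ is the Jacobian of the orthogonal projection of $\Sigma_{+}$ onto
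the unit ball of $\mathbb{R}^{2n}$, whose volume is $\pi^{n}/n!$.
\end{proof}

\subsection{A proof of Theorem \ref{A}}
(1) Let $0<s<r<\min(R,\pi)$. Distance spheres have measure zero. By the area formula,
Lemmas \ref{cover} and \ref{jacobian}, and Fact \ref{bishop},
\begin{equation}\label{chain}
\frac{V(r)}{\sin^{2n}r}
\leq\int_{A_{r}}q(v)\frac{\mathcal{J}(r,v)}{\sin^{2n}r}\,dv
\leq\int_{A_{r}}q(v)\frac{\mathcal{J}(s,v)}{\sin^{2n}s}\,dv
\leq\frac{V(s)}{\sin^{2n}s}.
\end{equation}
If $R>\pi/2$, we can take $\pi/2<s<r$ and obtain $V(r)<V(s)$, which is impossible.
Hence $R\leq\pi/2$. The monotonicity is \eqref{chain}, and it extends to $r=R$ by
continuity. Since $V/V_{0}\to1$ as $r\to0$, we also have $V\leq V_{0}$.

(2) In the first case, let $U'$ be the universal cover of $B(p,R)$. The pull-back of
$\omega$ is exact by the Hurewicz theorem.
In the second case, let $U'$ be the ball of radius $R$ in $T_{p}M$ with the K\"ahler
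structure pulled back by $\exp_{p}$. It is contractible, and by the Gauss lemma the
distance from the origin is the norm.

In both cases $U'$ has a point $p'$ over $p$ to which (1) applies with the same $R$.
The ball $B(p',r)$ maps onto $B(p,r)$ by a local isometry. Therefore $R\leq\pi/2$ and
$V(r)\leq\Vol B(p',r)\leq V_{0}(r)$.

Suppose that $V(r)=V_{0}(r)$. By (1), $\Vol B(p',s)=V_{0}(s)$ for all $s<r$. Apply
the first inequality of \eqref{chain} in $U'$ at radius $s$. It shows that almost
every $v\in\Sigma_{+}$ lies in $A_{s}$ and has $\mathcal{J}(s,v)=\sin^{2n}s$.
By Fact \ref{bishop} and continuity, all planes containing $\dot\gamma_{v}$ have
curvature $1$, up to time $r$, for every $v\in\Sigma_{+}$.

Now take $q(v)=0$ and use \eqref{oneill}. Along each unit speed geodesic $c$ of $M$
from $p$, up to length $r$,
\begin{equation*}
R(X,\dot c)\dot c=X+3g(X,J\dot c)J\dot c\qquad(X\perp\dot c).
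\end{equation*}
Since $J$ is parallel, this is the Jacobi operator of $\CP^{n}$. Hence $\exp_{p}$
defines a local isometry from the ball of radius $r$ in $\CP^{n}$ onto $B(p,r)$. It is
holomorphic because it preserves $J$ at the center, and it is injective because the
two volumes agree. The converse is clear. \qed

\subsection{Some consequences}
\begin{cor}\label{cheng}
In the situation of Theorem \ref{A}(1), suppose that $R<\pi/2$. Then the first
Dirichlet eigenvalue of $B(p,R)$ is at most that of the ball of radius $R$ in
$\CP^{n}$.
\end{cor}
\begin{proof}
Let $\varphi(r)$ be the first eigenfunction of the model ball, with eigenvalue
$\Lambda$. It is positive and decreasing on $[0,R)$, and
$(V_{0}'\varphi')'=-\Lambda V_{0}'\varphi$. Integration gives
$-V_{0}'\varphi'\geq\Lambda\varphi V_{0}$.

Put $\Psi=\varphi'^{2}-\Lambda\varphi^{2}$. Then
$\Psi V_{0}'=(V_{0}'\varphi\varphi')'$ and $\Psi V_{0}-V_{0}'\varphi\varphi'\geq0$.
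The function $\vartheta=V/V_{0}$ is locally Lipschitz and non-increasing. Integrating
by parts,
\begin{equation*}
\int_{0}^{R}\Psi V'\,dr
=\int_{0}^{R}(\Psi V_{0}-V_{0}'\varphi\varphi')\,\vartheta'\,dr\leq0.
\end{equation*}
So the Rayleigh quotient of $\varphi(d(p,\cdot))$ is at most $\Lambda$.
\end{proof}

\begin{cor}\label{nodal}
Let $S$ be a complete Sasaki manifold of dimension $2n+1$ with
$Ric^{T}\geq\tau g^{T}$, $\tau>0$. Let $f:S\to\mathbb{C}$ be a smooth function with
$\xi f=\sqrt{-1}\,cf$ for a real constant $c\neq0$. Then every $x\in S$ satisfies
\begin{equation*}
d(x,f^{-1}(0))\leq\frac{\pi}{2}\sqrt{\frac{2n+2}{\tau}}.
\end{equation*}
\end{cor}
\begin{proof}
Suppose that $f$ has no zero in $B(x,R)$. Let $W$ be the universal cover of the
component of $\{f\neq0\}$ containing $x$. The Reeb field is complete on $W$, and
$\theta=c^{-1}\arg f$ is a real function with $\xi\theta=1$. So $W=M\times\mathbb{R}$,
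where $M$ carries the transverse K\"ahler metric. Its K\"ahler form is exact, because
$\eta-d\theta$ is basic.

Horizontal geodesics from $x$ avoid $f^{-1}(0)$ up to length $R$. Hence the closed
balls of radius less than $R$ about the corresponding point of $M$ are compact.
Now apply Theorem \ref{A}(1) to the metric $\frac{\tau}{2n+2}g^{T}$.
\end{proof}

The corollary applies to every homogeneous holomorphic function of positive degree on
the cone, whether or not the Reeb field is quasi-regular. Equality is attained by a
linear function on the round sphere.

\section{A proof of Theorem B}
Let $u$ be as in Theorem \ref{B}, and put $\omega=\ddb u$.
Since $\omega_{0}$ is Ricci-flat, \eqref{KE} shows that the Ricci form of $\omega$ is
$(N+1)\omega$. Norms, gradients and divergences now refer to $\omega$. We write
$\Box f={\rm tr}_{\omega}\ddb f$, so that $\Box u=N$.

In the frame of Subsection \ref{frame}, equation \eqref{KE} reads
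\begin{equation}\label{det}
\det(u_{A\bar B})=\lambda e^{Nt-(N+1)u}.
\end{equation}
Thus $d\mu=\lambda e^{Nt-(N+1)u}\,dt\,d\sigma$ is a constant multiple of $\omega^{N}$.

Both $u$ and its Laplacian with respect to $\omega_{0}$ are bounded. The interior
gradient estimate on rescaled annuli therefore gives
\begin{equation}\label{grad}
|\partial u|\leq C'/r.
\end{equation}

The combination of an auxiliary subharmonic function with a Pohozaev identity goes
back to Weinberger's work on overdetermined problems \cite{W}.

\subsection{A subharmonic function}
Put
\begin{equation*}
P=|\partial u|^{2},\qquad D_{ij}=\nabla_{i}\nabla_{j}u-u_{i}u_{j},\qquad
v=\log(1+P)-u.
\end{equation*}
Up to a constant, $e^{v}$ is the squared norm of $dz_{0}$ for the Ricci-flat cone
metric with potential $|z_{0}|^{2}e^{u}$. The next lemma is Bochner's formula for this
holomorphic $1$-form, and we verify it directly.

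\begin{lem}\label{sub}
We have $\Box v\geq|D|^{2}/(1+P)^{2}$. If $D\equiv0$, then $v$ is constant.
\end{lem}
\begin{proof}
Use a unitary frame for $\omega$, and put $X_{i}=D_{ij}u_{\bar j}$.
Since $u_{i\bar j}=\delta_{ij}$,
\begin{equation*}
P_{i}=X_{i}+(1+P)u_{i}.
\end{equation*}
Hence $v_{i}=X_{i}/(1+P)$, which proves the second assertion. Bochner's formula gives
\begin{equation*}
\Box P=|\nabla_{i}\nabla_{j}u|^{2}+N+(N+1)P
=|D|^{2}+2\Real(X_{i}u_{\bar i})+(1+P)(P+N).
\end{equation*}
We also have
\begin{equation*}
|\partial P|^{2}=|X|^{2}+2(1+P)\Real(X_{i}u_{\bar i})+(1+P)^{2}P.
\end{equation*}
Therefore
\begin{equation*}
\Box v=\frac{\Box P}{1+P}-\frac{|\partial P|^{2}}{(1+P)^{2}}-N
=\frac{|D|^{2}}{1+P}-\frac{|X|^{2}}{(1+P)^{2}},
\end{equation*}
and the first assertion follows from $|X|^{2}\leq P|D|^{2}$.
\end{proof}

\subsection{Computations on the boundary}
Near $S=\{t=0\}$ write $u=wt+\frac12\hat wt^{2}+O(t^{3})$, where $w$ and $\hat w$ are
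functions on $S$. By \eqref{hess}, on $S$ we have
\begin{equation*}
u_{0\bar0}=\hat w,\qquad u_{\alpha\bar0}=w_{\alpha},\qquad
u_{\alpha\bar\beta}=w\delta_{\alpha\beta}.
\end{equation*}
In particular $w>0$, and \eqref{det} gives
\begin{equation}\label{second}
\hat w=\lambda w^{-n}+|\partial_{b}w|^{2}/w.
\end{equation}

The gradient $Y=\nabla^{1,0}f$ is the solution of $Y^{A}u_{A\bar B}=f_{\bar B}$.
Solving this system on $S$ with the help of \eqref{second}, we find
\begin{equation}\label{normal}
\lambda Y^{0}=w^{n}\Big(f_{\bar0}-\frac1w\sum_{\alpha}w_{\alpha}f_{\bar\alpha}\Big),
\qquad wY^{\beta}=f_{\bar\beta}-Y^{0}w_{\bar\beta}.
\end{equation}
The flux of any vector field $Y$ through $S$, with respect to $d\mu$, is
$\int_{S}\lambda\,dt(Y)\,d\sigma$. For a field of type $(1,0)$ we have $dt(Y)=Y^{0}$.

\begin{lem}\label{P}
On $S$ we have $P=w^{N+1}/\lambda$ and
\begin{equation*}
\partial_{t}\log P=(N+1)\lambda w^{-N}-N+(N+1)w
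+\frac{Lw}{w}+n\frac{|\partial_{b}w|^{2}}{w^{2}}.
\end{equation*}
\end{lem}
\begin{proof}
Let $H=(u_{\alpha\bar\beta})$ be the tangential block, with inverse
$H^{\alpha\bar\beta}$. Taking the Schur complement of $H$,
\begin{equation*}
P=\frac{\det H}{\det(u_{A\bar B})}
\big|u_{\bar0}-H^{\alpha\bar\beta}u_{\alpha\bar0}u_{\bar\beta}\big|^{2}
+H^{\alpha\bar\beta}u_{\alpha}u_{\bar\beta}.
\end{equation*}
The last term is $O(t^{2})$. By \eqref{second},
\begin{equation*}
u_{\bar0}-H^{\alpha\bar\beta}u_{\alpha\bar0}u_{\bar\beta}
=w+t\big(\lambda w^{-n}+\tfrac{\sqrt{-1}}{2}\xi w\big)+O(t^{2}).
\end{equation*}
Moreover, $\det H=w^{n}+tw^{n-1}(n\hat w+Lw)+O(t^{2})$. Together with \eqref{det},
this gives $P=w^{N+1}/\lambda$ on $S$, and
\begin{equation*}
\partial_{t}\log P=2\lambda w^{-N}+\frac{n\hat w+Lw}{w}-N+(N+1)w.
\end{equation*}
It remains to substitute \eqref{second}.
\end{proof}

The two identities that we need involve the same function on $S$, namely
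\begin{equation*}
E=\lambda+w^{N+1}-w^{N}.
\end{equation*}

\begin{prop}\label{flux}
We have
\begin{equation*}
\int_{\Omega}\Box v\,d\mu\leq
N\int_{S}\Big(E-\frac{E^{2}}{\lambda+w^{N+1}}\Big)d\sigma.
\end{equation*}
\end{prop}
\begin{proof}
We first dispose of the vertex. Let $\chi_{\varepsilon}=\chi(r/\varepsilon)$, where
$\chi$ is smooth and non-decreasing, vanishes on $[0,1]$, and equals $1$ on
$[2,\infty)$. By \eqref{grad}, $|v|\leq C''(1+|\log r|)$. Since $\omega$ is uniformly
equivalent to $\omega_{0}$ and $N\geq2$,
\begin{equation*}
\int_{\Omega}v\,\Box\chi_{\varepsilon}\,d\mu
=O(\varepsilon^{2N-2}|\log\varepsilon|)\longrightarrow0.
\end{equation*}
Recall that $\Box v=\dv\nabla^{1,0}v\geq0$. Green's formula, monotone convergence and
\eqref{normal} now give
\begin{equation*}
\int_{\Omega}\Box v\,d\mu=\int_{S}w^{n}
\Big(\partial_{t}v-\frac1w\Real\sum_{\alpha}w_{\alpha}v_{\bar\alpha}\Big)d\sigma.
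\end{equation*}

On $S$, Lemma \ref{P} yields
\begin{equation*}
\partial_{t}v=\frac{P}{1+P}\big(\partial_{t}\log P-w-\lambda w^{-N}\big),\qquad
v_{\bar\alpha}=\frac{P}{1+P}\,\frac{(N+1)w_{\bar\alpha}}{w}.
\end{equation*}
Put $\psi(w)=w^{n}P/(1+P)=w^{2N}/(\lambda+w^{N+1})$, which is an increasing function
of $w$. Substituting the formula for $\partial_{t}\log P$, we obtain
\begin{equation*}
\int_{\Omega}\Box v\,d\mu=\int_{S}\psi(w)
\Big(Nw^{-N}E+\frac{Lw}{w}-2\frac{|\partial_{b}w|^{2}}{w^{2}}\Big)d\sigma.
\end{equation*}
By \eqref{parts}, the last two terms contribute
\begin{equation*}
-\int_{S}\big(w\psi'(w)+\psi(w)\big)\frac{|\partial_{b}w|^{2}}{w^{2}}\,d\sigma\leq0.
\end{equation*}
For the first term, observe that
\begin{equation*}
\psi(w)w^{-N}=\frac{w^{N}}{\lambda+w^{N+1}}=1-\frac{E}{\lambda+w^{N+1}}. \qedhere
\end{equation*}
\end{proof}

\subsection{A Pohozaev identity}
\begin{prop}\label{poho}
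We have $\int_{S}E\,d\sigma=0$.
\end{prop}
\begin{proof}
Put $\phi=Z_{0}u$. The field $Z_{0}$ preserves $dt\,d\sigma$, so the formula for
$d\mu$ gives $\dv Z_{0}=N-(N+1)\phi$.
Since $Z_{0}$ is holomorphic, $\phi_{\bar j}=Z_{0}^{i}u_{i\bar j}$. Hence
\begin{equation*}
\dv(\phi\,\nabla^{0,1}u)=\phi\,\Box u+Z_{0}u=(N+1)\phi.
\end{equation*}
It follows that
\begin{equation*}
Y=Z_{0}+(\phi-1)\nabla^{0,1}u
\end{equation*}
is divergence free.

By \eqref{grad}, $\phi$ is bounded and $|Y|=O(1/r)$. So the flux of $Y$ through
$\{r=\varepsilon\}$ is $O(\varepsilon^{2N-2})$, and its flux through $S$ must vanish.
On $S$ we have $\phi=w$, and \eqref{normal} gives
$\lambda\,dt(\nabla^{0,1}u)=w^{N}$. Thus $\lambda\,dt(Y)=\lambda+(w-1)w^{N}=E$.
\end{proof}

\subsection{Proof of Theorem B}
By Lemma \ref{sub} and Propositions \ref{flux} and \ref{poho},
\begin{equation*}
\int_{\Omega}\frac{|D|^{2}}{(1+P)^{2}}\,d\mu
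+N\int_{S}\frac{E^{2}}{\lambda+w^{N+1}}\,d\sigma\leq0.
\end{equation*}
Hence $D\equiv0$ and $E\equiv0$. The continuous function $w$ takes its values among
the finitely many roots of $w^{N}(1-w)=\lambda$. It is therefore a constant
$a\in(0,1)$. By Lemma \ref{sub}, $v$ is constant. Evaluating it on $S$, where
$P=a/(1-a)$, we get
\begin{equation}\label{const}
1+P=e^{u}/(1-a)\quad\text{on }\Omega.
\end{equation}

Next, $\nabla_{i}\nabla_{j}e^{-u}=-e^{-u}D_{ij}=0$, so the vector field
$e^{-u}\nabla^{1,0}u$ is holomorphic. By \eqref{normal}, it equals $Z_{0}/(1-a)$ on
$S$. Extend the difference of these two fields by zero across $S$. The extension is
continuous, and holomorphic off a smooth real hypersurface, so it is holomorphic.
Therefore it vanishes identically.

Applying both fields to $u$ and using \eqref{const}, we obtain
\begin{equation*}
Z_{0}u=(1-a)e^{-u}P=1-(1-a)e^{-u}.
\end{equation*}
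The real part of this equation is $\partial_{t}e^{u}=e^{u}-(1-a)$. Since $u=0$ at
$t=0$, we conclude that $e^{u}=1-a+ae^{t}$.

Conversely, this function has
\begin{equation*}
\det(u_{A\bar B})=(\partial_{t}u)^{n}\,\partial_{t}^{2}u=a^{N}(1-a)e^{Nt-(N+1)u},
\end{equation*}
so it solves \eqref{KE}. \qed

\medskip
For the unit ball $\mathbb{B}\subset\mathbb{C}^{N}$, the result can be restated for
the mean field equation of \cite{BB1}. Here
$dd^{c}=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$.

\begin{cor}
Let $N\geq2$ and $m>0$. The problem
\begin{equation*}
(dd^{c}\varphi)^{N}=m\,\frac{e^{-\varphi}dV}{\int_{\mathbb{B}}e^{-\varphi}dV},
\qquad\varphi|_{\partial\mathbb{B}}=0
\end{equation*}
has exactly one plurisubharmonic solution in $C^{\infty}(\bar{\mathbb{B}})$ if
$m<(N+1)^{N}$, and none otherwise.
\end{cor}
\begin{proof}
The function $u=\varphi/(N+1)$ solves \eqref{KE} for some $\lambda>0$. Hence
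$\varphi=(N+1)\log(1-a+a|z|^{2})$ with $a\in(0,1)$. The total mass of
$(dd^{c}\varphi)^{N}$ is $((N+1)a)^{N}$, and this determines $a$.
\end{proof}

\section{Concluding remarks}
The exactness in Theorem \ref{A}(1) cannot be dropped. For $n\geq2$, the product
$(\CP^{1})^{n}$ with $Ric=(2n+2)g$ has diameter $\pi\sqrt{n/(2n+2)}>\pi/2$. Its
geodesic spheres of radius near $\pi/2$ have area bounded away from zero. Since
$V_{0}'(\pi/2)=0$, the ratio $V/V_{0}$ increases just before $\pi/2$.

This example does not contradict the inequality $V(r)\leq V_{0}(r)$. Our argument does
not decide that inequality for a ball containing a sphere of nonzero symplectic area.
Over such a ball the lift is at best a circle bundle, and a whole fiber can lie in
$K_{r}$. That fiber has no highest point, so Lemma \ref{cover}(1) fails.

The hypothesis of Theorem \ref{A}(1) is automatic for K\"ahler-Einstein fillings.
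If $\omega=\ddb u$ has Ricci form $(N+1)\omega$ on a compact complex manifold with
boundary, then the theorem applies to $\frac12\omega$ on every ball in the interior.
In particular, every point lies within distance $\pi/2$ of the boundary. The solutions
of Theorem \ref{B} on $\mathbb{B}$ are the geodesic balls of radius $\arcsin\sqrt a$
in $\CP^{N}$, so this bound is optimal.

Finally, the uniform equivalence of $\omega$ and $\omega_{0}$ in Theorem \ref{B} is
used only to discard boundary terms at the vertex. We have not treated arbitrary
bounded solutions on a singular cone.

\end{document}
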